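\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FS}{\omega_{\rm FS}}
\newcommand{\osf}{\omega_{\rm sf}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Large complex structure limits of hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Along any polarized maximal degeneration of hyperk\"ahler $2n$-folds, we show that the rescaled Ricci-flat metrics converge in the Gromov-Hausdorff sense to a special K\"ahler metric on $\CP^n$, and are exponentially close to semi-flat away from the singular fibers. The singular set has finite positive Hausdorff measure in real codimension $2$. The limit is homeomorphic to the essential skeleton of the degeneration, which is therefore $\CP^n$.
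\end{abstract}

\maketitle

\section{Introduction}

In this paper a hyperk\"ahler manifold is a compact simply connected K\"ahler manifold $M$ of dimension $2n$ whose holomorphic $2$-forms are the multiples of one symplectic form. Its Beauville-Bogomolov-Fujiki form is denoted by $q$. Each K\"ahler class contains a unique Ricci-flat metric, and our subject is the collapse of these metrics to half their dimension.

The model case is a Lagrangian fibration $f:M\to N=\CP^n$, with discriminant $D$ and $N_0=N\setminus D$, together with the classes $f^*[\FS]+t\alpha$, where $\alpha$ is K\"ahler and $t\to0$. Building on \cite{GW,GTZ,GTZ2}, Tosatti-Zhang \cite{TZ} proved that if $M$ is projective then the metrics converge to the completion of a special K\"ahler metric on $N_0$, that this completion is homeomorphic to $N$, and that $D$ has Hausdorff codimension at least $2$ in it. Song-Tian-Zhang \cite{STZ} and Sz\'ekelyhidi \cite{Sz} have since proved the analogous statements for all fibrations of projective Calabi-Yau manifolds.

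These results keep the complex structure fixed, but the conjecture behind them does not. Let $(X_\zeta,L)$, $0<|\zeta|\ll1$, be the fibers near a puncture of a polarized algebraic family of hyperk\"ahler manifolds over a curve. After a finite base change we assume that the family has a semistable model. It is a {\em maximal degeneration} if the logarithm $\mathcal N$ of the monodromy on $H^2$ satisfies $\mathcal N^2\neq0$, or equivalently if its essential skeleton $\Sk(X)$ has dimension $2n$ \cite{KLSV}. Let $g_\zeta$ be the Ricci-flat metric in $c_1(L)$. The following is the hyperk\"ahler case of conjectures of Gross-Wilson \cite{GW}, Kontsevich-Soibelman \cite{KS,KS2} and Todorov; see \cite[Section 5]{TZ}.

\begin{conjecture}\label{con}
For a maximal degeneration, as $\zeta\to0$:
\begin{itemize}
\item[(a)] The spaces $(X_\zeta,g_\zeta/|\log|\zeta||)$ have a Gromov-Hausdorff limit. It is the completion of an integral affine manifold of real dimension $2n$ with a Monge-Amp\`ere metric, whose complement has Hausdorff codimension at least $2$.
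\item[(b)] Away from the singular set, the metrics are semi-flat up to exponentially small errors.
\item[(c)] The limit and $\Sk(X)$ are both homeomorphic to $\CP^n$.
\end{itemize}
\end{conjecture}

For $K3$ surfaces, part (a) is due to Odaka-Oshima \cite{OO}; see \cite{OT} for all other limits in that case. In higher dimensions it was known for those degenerations whose hyperk\"ahler rotation is of the model form above \cite{TZ}. For general Calabi-Yau manifolds, the work of Li \cite{Li3} and Blum-Liu \cite{BL} controls the metric on an open set of almost full measure. Engel-Mauri \cite{EM} recently showed that $X_\zeta$ has a global special Lagrangian fibration when $b_2\geq5$. For the metric limit they refer to \cite[Theorem 5.2]{TZ}. That theorem concerns a fixed fibration and a fixed segment of K\"ahler classes, whereas after rotating a general degeneration the complex structure moves, and the class may approach walls of the K\"ahler cone. As for (c), $\Sk(X)$ is known to have the rational homology of $\CP^n$ \cite{KLSV}, and to be $\CP^n$ for Hilbert schemes and Kummer varieties built from degenerating surfaces \cite{BM}.

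\begin{theorem}\label{main}
Conjecture \ref{con} holds for every maximal degeneration of hyperk\"ahler manifolds. The limit is the completed special K\"ahler base of a Lagrangian fibration, and the errors in {\rm(b)} are $O(|\zeta|^c)$ in every $C^k$ norm, with $c>0$ depending on the compact set.
\end{theorem}

The precise form of (b) is given in section \ref{sectlimit}. Part (a) is a case of a statement about arbitrary sequences of hyperk\"ahler metrics. Fix a component $\mathfrak M$ of the moduli space of marked hyperk\"ahler manifolds with lattice $\Lambda$, and a primitive isotropic $\ell\in\Lambda$. The K\"ahler forms of a marked hyperk\"ahler metric $g$ in $\mathfrak M$ span a positive $3$-plane $W\subset\Lambda_\R$. Let $\ell_W$ be the orthogonal projection of $\ell$ to $W$, put $t(g)=2q(\ell_W)$, and let $P(g)$ be the image of $W\cap\ell^\perp$ in $\ell^\perp/\R\ell$. We scale $g$ so that its K\"ahler classes have square $2t(g)$.

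\begin{theorem}\label{cusp}
To each positive $2$-plane $P\subset\ell^\perp/\R\ell$ there corresponds a metric space $N_P$, homeomorphic to $\CP^n$, which is the completed special K\"ahler base of a Lagrangian fibration. If $t(g_i)\to0$ and $P(g_i)\to P$, then the metrics $g_i$ converge to $N_P$ in the Gromov-Hausdorff sense.
\end{theorem}

For smooth manifolds, this is the part of the conjecture of Odaka-Oshima \cite[Chapter 8]{OO} that concerns the boundary strata attached to isotropic lines. We also sharpen the dimension bound of \cite{TZ,Sz}.

\begin{theorem}\label{measure}
In the completed special K\"ahler base of any Lagrangian fibration $M\to\CP^n$ we have $0<\mathcal H^{2n-2}(D)<\infty$.
\end{theorem}

Theorems \ref{main} and \ref{cusp} use two results from recent preprints, stated in section \ref{sectper}: the hyperk\"ahler SYZ conjecture \cite{EM,OAI1}, and the fact that the base of a Lagrangian fibration is $\CP^n$ \cite{OAI2,Kim}. Sections \ref{sectgh}--\ref{sectsk} are independent of both. We take the homeomorphism type of the completed base from \cite{TZ}. We do not treat non-maximal degenerations, nor do we compare the affine structure of the limit with the non-Archimedean one.

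The paper is organized as follows. Section \ref{sectgh} deduces a collapsing theorem for families of fibrations from two estimates. These are proved in section \ref{secttorus}, with constants that stay bounded near the walls. In section \ref{sectsk} we prove Theorem \ref{measure}, and show that bounded semiconvex functions on $N_0$ are H\"older continuous across $D$. Section \ref{sectper} proves Theorem \ref{cusp}, following the strategy of \cite{OO} for $K3$ surfaces. Section \ref{sectsyz} proves Theorem \ref{main}; there the H\"older estimate produces the map to the skeleton.

\section{Gromov-Hausdorff collapsing in families}\label{sectgh}

Let $\mathcal M\to S$ be a smooth proper family of hyperk\"ahler manifolds $M_s$ over a ball $S\ni0$. Let $f:\mathcal M\to N=\CP^n$ be a holomorphic map whose restrictions $f_s$ are Lagrangian fibrations. Fix a positive multiple $\ell$ of $f_s^*c_1(\mathcal O(1))$, and scale $\FS$ so that $[f_s^*\FS]=\ell$.

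A {\em collapsing sequence} consists of points $s_i\to0$, positive numbers $t_i\to0$, and bounded classes $\beta_i\in H^{1,1}(M_{s_i},\R)$ such that
\begin{equation}\label{seq}
q(\beta_i)=0,\qquad q(\beta_i,\ell)=1,\qquad \ell+t_*\beta_i\ \text{ is K\"ahler},
\end{equation}
for some fixed $t_*>0$. The limits of the classes $\ell+t_*\beta_i$ need not be K\"ahler. We write $M_i,f_i$ for $M_{s_i},f_{s_i}$. Let $\omega_i$ be the Ricci-flat form in $\ell+t_i\beta_i$, with metric $g_i$, distance $d_i$ and normalized volume measure $\mu_i$. Constants are independent of $i$, which is assumed large.

\subsection{The base}\label{base}
Normalize the holomorphic symplectic form by $q(\re\sigma_s)=2$. Then $\omega_i$ and $\sqrt{t_i}\sigma_{s_i}$ form a hyperk\"ahler structure. Over a ball $U$ of regular values of $f_s$, fiberwise translations give a holomorphic action of $T=\R^{2n}/\mathbb Z^{2n}$, which preserves $\sigma_s$ and is simply transitive on the fibers. Its generators $\xi_a$ satisfy $\iota_{\xi_a}\re\sigma_s=f_s^*dy_a$ for local coordinates $y_1,\dots,y_{2n}$.

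All classes $\beta$ with $q(\beta,\ell)=1$ have the same restriction to a smooth fiber \cite{Vo,Ma}. Let $G_{ab}(y)$ be the inner product of $\xi_a$ and $\xi_b$ for the flat K\"ahler metric in this class. The {\em special K\"ahler metric} $g_{N,s}$, with form $\omega_{N,s}$, is defined by $\langle dy_a,dy_b\rangle=G_{ab}$. It does not depend on the phase of $\sigma_s$. For each phase, the $y_a$ are integral affine coordinates for a flat connection $\nabla$, and in these coordinates the metric is the Hessian of a function $\phi$ with $\det(\phi_{ab})$ constant \cite{Fr}, \cite[Section 4]{TZ}.

A holomorphic Lagrangian section over $U$ identifies $f_s^{-1}(U)$ with a lattice quotient of $T^*U$. This quotient carries the {\em semi-flat} form $f_s^*\omega_{N,s}+t\omega_{\rm SF}$ of \cite[Sections 3.1 and 5.2]{TZ}, which is hyperk\"ahler together with $\sqrt t\sigma_s$. It is $T$-invariant, makes $f_s$ a Riemannian submersion onto $g_{N,s}$, and has flat fibers of diameter $O(\sqrt t)$.

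Let $D$ be the discriminant of $f_0$, let $N_0=N\setminus D$, and write $g_N=g_{N,0}$. The weak limit $\nu$ of $(f_i)_*\mu_i$ is the normalized volume of $g_N$ on $N_0$. We use the following known facts.
\begin{itemize}
\item[(B1)] The identity of $N_0$ extends to a homeomorphism from the completion of $(N_0,g_N)$ onto $N$ \cite{TZ}. We denote the resulting distance on $N$ by $d$.
\item[(B2)] Every $y\in N_0$ is joined to almost every point by a minimizing geodesic contained in $N_0$ \cite[proof of Theorem 2.1]{TZ}, \cite[II, Theorem 3.7]{CC}.
\item[(B3)] $D$ is a nonempty hypersurface \cite[Proposition 4.1]{Hw}.
\end{itemize}
These are stated for projective $M_0$, and the general case reduces to that one. Indeed, the forms $\sigma_0+cf_0^*\FS$, $c\in\mathbb C$, define the {\em degenerate twistor deformation} of $M_0$, whose members are K\"ahler \cite{Ve2,SV2}. Along it $f_0$ remains a Lagrangian fibration with the same fibers, and $D$ and $g_N$ do not change. If $\alpha$ is a rational class close to a K\"ahler class, then the member with $c=-q(\sigma_0,\alpha)/q(\ell,\alpha)$ is projective.

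\subsection{Convergence}
The next proposition is proved in section \ref{secttorus}.

\begin{proposition}\label{est}
For a collapsing sequence:
\begin{itemize}
\item[(i)] ${\rm diam}(M_i,g_i)\leq C$ and $f_i^*\FS\leq C\omega_i$.
\item[(ii)] Over the regular values of $f_i$ there is a form $\omega_{{\rm sf},i}$, which over each ball is the semi-flat form with parameter $t_i$ for some Lagrangian section, with the following property. For each compact $K\subset N_0$ there are $c,C_k>0$ such that, over $K$,
$$\|\omega_i-\omega_{{\rm sf},i}\|_{C^k(\omega_{{\rm sf},i})}\leq C_ke^{-c/\sqrt{t_i}}\qquad\text{for all }k\geq0.$$
\end{itemize}
\end{proposition}

\begin{theorem}\label{family}
For a collapsing sequence,
$$\sup_{x,x'\in M_i}|d_i(x,x')-d(f_i(x),f_i(x'))|\to0.$$
\end{theorem}

\begin{proof}
By Bishop-Gromov, a ball of radius $r\leq1$ has $\mu_i$-measure at least $cr^{4n}$. Hence, given $r$, there is a compact $K\subset N_0$ such that $f_i^{-1}(K)$ is $r$-dense for large $i$. By (i) and (B1) the maps $f_i:(M_i,d_i)\to(N,d)$ are equicontinuous. So it suffices to treat points $x,x'$ over a fixed compact $K\subset N_0$.

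Up to an arbitrarily small error, distances between points of $K$ are realized by paths in a larger compact subset of $N_0$. Lifting these paths horizontally and using (ii), we get $d_i(x,x')\leq d(f_i(x),f_i(x'))+o(1)$.

For the reverse inequality, let $p$ be a section defining $D$, with Fubini-Study norm $|p|\leq1$, and let $u=\log|p|$. By (i), $\Delta(u\circ f_i)\geq-C$. Choose a smooth nondecreasing function $h$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and put $\chi_j=h(u+j+1)$. Omitting $f_i$ from the notation,
\begin{equation}\label{cutoff}
\int|\nabla\chi_j|^2d\mu_i\leq C\int\langle\nabla\chi_j,\nabla u\rangle d\mu_i=-C\int\chi_j\Delta u\,d\mu_i\leq C.
\end{equation}
Thus $\limsup_i\|\nabla\chi_j\|_{L^1(\mu_i)}\leq C\nu(u\leq-j)^{1/2}$, which tends to $0$ as $j\to\infty$.

Let $v$ be the pullback of $\chi_j\,d(f_i(x),\cdot)$. For fixed $j$, (ii) gives $|\nabla v|\leq1+o(1)+C|\nabla\chi_j|$. By the segment inequality of Cheeger-Colding \cite{CC0}, there are $z\in B(x,r)$ and $z'\in B(x',r)$ with
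$$|v(z)-v(z')|\leq(1+o(1))\,d_i(z,z')+Cr^{-4n}\|\nabla\chi_j\|_{L^1(\mu_i)}.$$
For small $r$ and large $j$ we have $\chi_j=1$ on both balls. Now let $i\to\infty$, then $j\to\infty$, then $r\to0$, and use equicontinuity.
\end{proof}

\section{Estimates on torus fibrations}\label{secttorus}

In this section we prove Proposition \ref{est}. We drop the index $i$ and write $\Delta=\tr_\omega\ddbar$. Fix K\"ahler forms $\omega_M$ on $M_s$ depending smoothly on $s$. Then $\mu$ is uniformly comparable to $\omega_M^{2n}$.

\subsection{Global estimates}
The diameter bound is proved as in \cite{To0}. Since $\int\tr_{\omega_M}\omega\,d\mu\leq C$, the straight segments in a fixed coordinate ball have bounded average length. So there are $x$ and a uniform $R$ with $\mu(B(x,R))\geq1/R$. If $x'$ is at distance $\rho>2R$ from $x$, Bishop-Gromov gives
$$1/R\leq\mu(B(x',\rho+R))-\mu(B(x',\rho-R))\leq CR/\rho.$$
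This bounds $\rho$. As $\Ric=0$, the Green function estimates that follow from \cite{LY} now give
\begin{equation}\label{green}
\sup w\leq\int w\,d\mu+C\|(\Delta w)_-\|_{L^{2n+1}(\mu)}
\end{equation}
for every smooth function $w$.

We prove the Schwarz lemma of \cite{To1} first with a weight, in the manner of Tsuji, and then remove the weight. Let $e=\tr_\omega f^*\FS$. The Fujiki relation gives $\int e\,d\mu=n$, and the Chern-Lu inequality gives
\begin{equation}\label{chernlu}
\Delta\log(1+e)\geq-Ae
\end{equation}
for a uniform $A$. Put $\tau=t/t_*\leq1/2$. Let $\theta$ be the $\omega_M$-harmonic representative of $\ell+t_*\beta$, which is uniformly bounded. By \eqref{seq} there is a K\"ahler form $\theta+\ddbar\psi$, and we can write
$$\omega=(1-\tau)f^*\FS+\tau\theta+\ddbar\psi',\qquad\sup\psi=\sup\psi'=0.$$
Both $\psi$ and $\psi'$ are $C\omega_M$-plurisubharmonic. By Skoda's estimate, $\int|\psi'|d\mu\leq C$ and $\int \exp(-a\psi)d\mu\leq C$ for a uniform $a>0$.

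The function $w=\psi'-\tau\psi$ satisfies $\Delta w\leq2n-e/2$, and therefore
$$\Delta\big(\log(1+e)-2Aw\big)\geq-4nA.$$
The function in parentheses has mean at most $C$, so it is at most $C$ by \eqref{green}. Hence
$$1+e\leq C\exp(2Aw)\leq C\exp(-2A\tau\psi).$$
Since $\tau\to0$, this bounds $e$ in $L^{2n+1}(\mu)$. A second application of \eqref{green}, now to \eqref{chernlu}, gives $e\leq C$. This proves (i).

\subsection{The semi-flat form}
Over the regular values of $f$, let $\bar\omega$ be the $T$-average of $\omega$. It is a K\"ahler form.

\begin{lemma}\label{avg}
We have $\omega=\bar\omega+\ddbar\vp$, where $\vp$ has mean zero on each fiber. Moreover $\bar\omega=\omega_V+f^*\omega_H$, where $\omega_H$ is a K\"ahler form on the base and, over any ball, $\omega_V=t\omega_{\rm SF}$ for some holomorphic Lagrangian section.
\end{lemma}

\begin{proof}
Define $\vp$ by the $\partial\bar\partial$-lemma on each fiber. The closed $(1,1)$-form $\gamma=\omega-\bar\omega-\ddbar\vp$ vanishes on the fibers and has zero average. Let $v$ be a $T$-invariant $(1,0)$ lift of a local vector field on the base. By Cartan's formula, $\iota_v\gamma$ restricts to a closed $(0,1)$-form on each fiber. Such a form is translation invariant, so it vanishes, having zero average. Thus $\gamma$ is horizontal and closed. It is therefore a pullback, and so $\gamma=0$.

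The $1$-forms $\iota_{\xi_a}\bar\omega$ are closed, and the numbers $\bar\omega(\xi_a,\xi_b)$ are constant, being periods of $t\beta$. So the orthogonal complement of the fibers is a flat $T$-connection whose leaves are local holomorphic sections. The vertical part $\omega_V$ of $\bar\omega$ is closed and has constant coefficients in the corresponding trivialization. It is thus the form $t\omega_{\rm SF}$ determined by a leaf. The remainder is closed and horizontal, hence equal to some $f^*\omega_H$.

It remains to see that the leaves are Lagrangian. The restriction of $\sigma$ to a leaf is a constant multiple of $f_*(\sigma\wedge\bar\omega^n)$. This equals $f_*(\sigma\wedge\omega^n)$, since the difference is $\partial\bar\partial$ of the fiber integral of an $(n+1,n-1)$-form, which is zero. But $f_*(\sigma\wedge\omega^n)$ is a closed $(2,0)$-current on $\CP^n$, so it vanishes.
\end{proof}

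We set $\osf=\omega_V+f^*\omega_{N,s}$. Then $\osf^{2n}=\omega^{2n}$, because both forms are hyperk\"ahler with $\sqrt t\sigma$.

\subsection{Exponential decay}
We work over a ball $U\Subset N_0$, which we shrink finitely many times. Lift $\osf$ to $T^*U$ and dilate the fibers by $\sqrt t$. The result is independent of $t$ and invariant under a group that is transitive on the fibers \cite[Section 3.1]{TZ}. So every point has a holomorphic chart of unit size on this cover in which $\osf$ is uniformly equivalent to the Euclidean metric, with all derivatives bounded.

Since $g$ is hyperk\"ahler, contraction with $\sqrt t\re\sigma$ is an isometry from vectors to covectors. Hence
\begin{equation}\label{dual}
H_{ab}:=\langle f^*dy_a,f^*dy_b\rangle_g=t^{-1}g(\xi_a,\xi_b).
\end{equation}
It follows that {\em the fiberwise average of $H_{ab}$ is exactly $G_{ab}$}. By (i) we have $|H_{ab}|\leq C$. So the Laplacian of $\vp$ along a fiber, for the flat metric $G$, is $O(t)$, and $|\vp|+|\xi_a\vp|\leq Ct$.

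Next comes a local form of the second order estimate of \cite{GTZ}. Let $F=\tr_\omega\osf$. Chern-Lu gives $\Delta\log F\geq-CF$, and (i) gives
$$\Delta\vp\leq2n-\tr_\omega\omega_V\leq C-F.$$
If $\eta$ is a cutoff function pulled back from $U$, then $\Delta\log\eta^2\geq-C/\eta^2$, again by (i). For large $A'$, the maximum principle for $\log(\eta^2F)-A'\vp$ yields $\eta^2F\leq C$. Since the volume forms agree, $C^{-1}\osf\leq\omega\leq C\osf$. The interior Calabi and Schauder estimates then bound all derivatives of $\omega$, and hence of $\bar\omega$ and $\vp$, in our charts.

Let $h=\xi_a\vp$. The Lie derivative of $\omega$ along $\xi_a$ is $\ddbar h$, and $\xi_a$ preserves $\omega^{2n}$. Therefore $\Delta h=0$. Let $I(r)$ be the integral of $h^2d\mu$ over the preimage of the ball of radius $r$ concentric with $U$. The function $h$ has mean zero on each fiber, and $|\xi_b|_g^2\leq Ct$. The Poincar\'e inequality on $T$, followed by the Caccioppoli inequality with a cutoff from the base, gives
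$$I(r)\leq Ct\rho^{-2}I(r+\rho).$$
Take $\rho$ to be a large multiple of $\sqrt t$ and iterate about $t^{-1/2}$ times. This shows that $h$, and hence $\vp$, is $O(e^{-c/\sqrt t})$ in $L^2$. By interpolation, $\omega-\bar\omega$ is exponentially small in every $C^k$.

Consequently $H_{ab}$ is exponentially close to the inverse of the metric $\omega_H$. Averaging over $T$ and using \eqref{dual}, we find that $\omega_H-\omega_{N,s}$ is exponentially small in every $C^k$. This proves (ii).\qed

\section{Special K\"ahler geometry near the discriminant}\label{sectsk}

\subsection{Comparison geometry}
By Theorem \ref{family} for a constant family, $(N,d,\nu)$ is a measured limit of Ricci-flat manifolds. It is therefore doubling and satisfies a Poincar\'e inequality \cite[III]{CC}. By \eqref{cutoff}, the cutoffs $k^{-1}\sum_{k<j\leq2k}\chi_j$ have energy $O(1/k)$, so $D$ has zero capacity. Hence the Caccioppoli, mean value and weak Harnack inequalities hold on balls of $N$, for bounded sub- and supersolutions defined on $N_0$.

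In affine coordinates the Christoffel symbols of $g_N$ are $\frac12\phi^{cd}\phi_{abd}$. Calabi's formula for Monge-Amp\`ere metrics reads $\Ric_{ab}=\frac14\phi^{cc'}\phi^{dd'}\phi_{acd}\phi_{bc'd'}$. Thus $\Ric\geq0$, and a unit speed geodesic $\gamma$ has affine acceleration
\begin{equation}\label{accel}
|\nabla_{\dot\gamma}\dot\gamma|^2\leq\Ric(\dot\gamma,\dot\gamma).
\end{equation}
Also, the Riemannian Laplacian is $\Delta=\phi^{ab}\partial_a\partial_b$.

Fix $y\in N_0$ and write the volume form in polar coordinates as $J(\rho,\theta)\rho^{2n-1}d\rho\,d\theta$. We put $J=0$ once the geodesic stops minimizing or leaves $N_0$. By (B2) these coordinates cover almost all of $N$. The Riccati inequality gives $\partial_\rho(-\rho^2\partial_\rho\log J)\geq\rho^2\Ric(\partial_\rho,\partial_\rho)$. So $J\leq1$ is nonincreasing in $\rho$, and
\begin{equation}\label{riccati}
\int_0^r\rho^2\Ric(\partial_\rho,\partial_\rho)\,d\rho\leq4r\log\frac{J(r,\theta)}{J(2r,\theta)}.
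\end{equation}
In particular $cr^{2n}\leq\nu(B(y,r))\leq Cr^{2n}$ for $r\leq1$. By density this holds for all $y\in N$.

\subsection{The size of the discriminant}
\begin{proof}[Proof of Theorem \ref{measure}]
Take a collapsing sequence in the constant family. By Proposition \ref{est}(i), $d\geq c\,d_{\rm FS}$. Together with (B3) this gives $\mathcal H^{2n-2}(D)>0$.

For the upper bound we estimate a Lelong number by the heat flow. Let $u=\log|p|\circ f$ as before. Then $\lambda_i=(\Delta_{g_i}u+C)\mu_i$ is a positive measure of mass $C$. Let $\lambda$ be a weak subsequential limit of $f_*\lambda_i$.

Fix $y\in D$ and $x\in f^{-1}(y)$, and let $P_r$ be the heat semigroup of $g_i$. We have $|p|\circ f\leq Cd_i(x,\cdot)$. Jensen's inequality and the Gaussian bounds of \cite{LY} give $P_\tau u(x)\leq\frac12\log\tau+C$. Also $P_1u(x)\geq-C$, because $u$ is bounded in $L^1$. Integrate $\partial_rP_ru=P_r\Delta u$ over $[\tau,1]$, apply the Gaussian bound, and let $i\to\infty$. We obtain
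$$\tfrac12\log\tfrac1\tau-C\leq C\int_\tau^1r^{-n}\int_Ne^{-d(y,z)^2/5r}d\lambda(z)\,dr.$$
If $\lambda(B(y,\rho))\leq\delta\rho^{2n-2}$ for all small $\rho$, the right side is at most $C\delta\log\frac1\tau+O(1)$. Hence $\limsup_{\rho\to0}\rho^{2-2n}\lambda(B(y,\rho))\geq c$ at every $y\in D$. The Vitali covering lemma now gives $\mathcal H^{2n-2}(D)\leq C\lambda(N)<\infty$.
\end{proof}

\subsection{Semiconvex functions}
By \eqref{accel} and \eqref{riccati}, most geodesics are almost affine lines at all but boundedly many scales. This has the following consequence.

\begin{proposition}\label{holder}
Let $U$ be a bounded function on $N_0$ such that $U+\phi$ is convex in every affine chart. Then $U$ extends to a H\"older continuous function on $(N,d)$.
\end{proposition}

\begin{proof}
Fix $y\in N_0$; no constant will depend on $y$. Put
$$a(r)=\sup_{B(y,r)\cap N_0}U,\qquad E(r)=\max\{a(r)-a(r/4),\,r\}.$$
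We have $\Delta U\geq-2n$. The weak Harnack inequality for $a(r)-U$ gives $a(r)-a(r/16)\leq C(a(r)-a(r/4)+r^2)$, and so
\begin{equation}\label{bad}
E(r/4)\leq CE(r)\qquad(r\leq1).
\end{equation}
Let $j(r)=\int J(r,\theta)d\theta$. We claim that there are $\delta,r_0>0$ such that
\begin{equation}\label{good}
E(r/4)\leq\tfrac34E(r)\qquad\text{if }r\leq r_0\text{ and }j(r/16)-j(2r)\leq\delta.
\end{equation}

Suppose that the conclusion fails, so that $a(r/4)-a(r/16)>\frac34E(r)$. Rescale distances by $1/r$, write $B_\rho$ for the rescaled balls about $y$, and set
$$V=\max\Big\{\frac{U-a(r/4)}{E(r)},\,-\frac34\Big\}.$$
Then $V\leq1$ on $B_1$, $V=-\frac34$ on $B_{1/16}$, and $\sup_{B_{1/4}}V=0$. The affine Hessian of $V$ is at least $-r$ times the rescaled metric. By Caccioppoli, $\int_{B_{7/8}}|\nabla V|^2\leq C$.

Let $\Theta$ be the set of directions with $J(2,\theta)\geq(1-\sqrt\delta)J(\frac1{16},\theta)>0$. By hypothesis, the integral of $J(\frac1{16},\theta)$ over the complement of $\Theta$ is at most $\sqrt\delta$. For $\theta\in\Theta$, \eqref{riccati} gives $\int_{1/16}^1\Ric(\partial_\rho,\partial_\rho)d\rho\leq C\sqrt\delta$. By Cauchy-Schwarz, the quantity
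$$b(\theta)=\int_{1/16}^{7/8}|\nabla V|\Ric(\partial_\rho,\partial_\rho)^{1/2}d\rho$$
satisfies $\int_\Theta b(\theta)^2J(\tfrac1{16},\theta)\,d\theta\leq C\sqrt\delta$.

Along almost every radial geodesic, \eqref{accel} gives
$$\partial_\rho^2V\geq-r-|\nabla V|\Ric(\partial_\rho,\partial_\rho)^{1/2}$$
in the sense of distributions, as one sees by mollifying in affine charts. Compare $V$ with the linear function equal to $-\frac34$ at $\rho=\frac1{16}$ and to $1$ at $\rho=\frac78$. For almost every $\theta\in\Theta$ we get $V\leq-\frac16+r+b(\theta)$ when $\rho\leq\frac13$. So if $r_0\leq\frac1{24}$, then
$$\int_{B_{1/3}}(V+\tfrac18)_+^2\leq C\sqrt\delta.$$
The mean value inequality on balls of radius $\frac1{12}$ now gives
$$\tfrac18=\sup_{B_{1/4}}(V+\tfrac18)_+\leq C(\delta^{1/4}+r_0).$$
This is false for small $\delta$ and $r_0$, which proves \eqref{good}.

Since $j$ is monotone and bounded, the hypothesis of \eqref{good} fails for at most $C/\delta$ of the scales $r=4^{-k}r_0$. At those scales we use \eqref{bad}. It follows that $E(4^{-k}r_0)\leq C(3/4)^k$. Summing over $k$ and using the continuity of $U$ at $y$, we obtain $a(r)-U(y)\leq Cr^\alpha$ with $\alpha=\log_4\frac43$.
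\end{proof}

\section{Periods}\label{sectper}

Fix $\mathfrak M$ and $\ell$ as in Theorem \ref{cusp}. Let $\mathcal D_\ell$ be the space of periods orthogonal to $\ell$ for which $\ell$ lies in the closure of the positive cone. It is fibered over the space of positive $2$-planes $P\subset\ell^\perp/\R\ell$, and the fibers are the lines $\{\sigma+c\ell:c\in\mathbb C\}$. We use the following results; see \cite[Section 2]{SV} for a summary of the first two.
\begin{itemize}
\item[(P1)] The period map of $\mathfrak M$ is surjective. A point of $\mathfrak M$ is determined by its period and any one K\"ahler class. The monodromy group has finite index in $O(\Lambda)$ \cite{Ve1}. Over a very general period in $\mathcal D_\ell$ there is a single point of $\mathfrak M$, whose K\"ahler cone is the positive cone.
\item[(P2)] Suppose that $b_2\geq5$. The K\"ahler cones of the points over a given period are exactly the chambers cut out of the positive cone by the MBM classes of type $(1,1)$. There is a constant $A$ with $-A\leq q(\delta)<0$ for every primitive MBM class $\delta$ \cite{AV}.
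\item[(P3)] A nontrivial nef line bundle with $q=0$ is semiample and defines a Lagrangian fibration \cite{EM,OAI1}. If the manifold is projective, the base is $\CP^n$ \cite{OAI2,Kim}. The latter extends to all cases by the degenerate twistor deformation, as in section \ref{base}.
\item[(P4)] A Lagrangian fibration over $\CP^n$ with class $\ell$ extends to the local deformation space of $(M,\ell)$, giving a family as in section \ref{sectgh} \cite{Ma}.
\end{itemize}

The wall estimate in the next proof is a version of \cite[Claim 4.18]{OO}; see also \cite[Section 5]{EM}.

\begin{lemma}\label{compact}
Let $M_i\in\mathfrak M$ have periods $p_i\to p$ in $\mathcal D_\ell$, and K\"ahler classes $\ell+t_i\beta_i$ with $t_i\to0$, $\beta_i\to\beta$, $q(\beta_i)=0$ and $q(\beta_i,\ell)=1$. Then a subsequence is a collapsing sequence in a family whose central fiber has period $p$.
\end{lemma}

\begin{proof}
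Suppose first that $b_2\geq5$. Let $\delta$ be a primitive MBM class of type $(1,1)$ on $M_i$, orthogonal to $\ell+t\beta_i$ for some $0<t<2/A$. Write $\delta=a\ell+b\beta_i+w$ with $w\perp\ell,\beta_i$. Then $q(w)\leq0$, $b=q(\delta,\ell)\in\mathbb Z$ and $b+ta=0$. So $-A\leq q(\delta)\leq-2b^2/t$, which forces $a=b=0$. Hence the segment $\{\ell+t\beta_i:0<t<2/A\}$ lies in a single chamber as soon as one of its points does. This gives \eqref{seq} with $t_*=1/A$.

By (P2), only finitely many primitive MBM classes are orthogonal to some member of a given compact set of positive $3$-planes. Let $\Sigma$ be the finite set of those orthogonal to $p$ and $\ell+t_*\beta$. After passing to a subsequence, the subset $\Sigma'\subset\Sigma$ of classes orthogonal to $p_i$ is independent of $i$, and so are the signs of $q(\delta,\ell+t_*\beta_i)\neq0$ for $\delta\in\Sigma'$.

For one large $i$, project $\ell+t_*\beta_i$ to the $(1,1)$ classes of $p$, and perturb it off all walls. This gives a class $\alpha$, close to $\ell+t_*\beta$, with the same signs on $\Sigma'$. Let $M_0\in\mathfrak M$ have period $p$ and K\"ahler class $\alpha$. The class $\alpha$ is proportional to some $\ell+t'\beta'$ with $q(\beta')=0$, $q(\beta',\ell)=1$ and $t'<2/A$. By the first paragraph, $\ell$ is nef on $M_0$. So (P3) and (P4) give a family of Lagrangian fibrations centered at $M_0$.

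Let $M_i'$ be its member with period $p_i$. For large $i$, the $(1,1)$ part $\alpha_i$ of $\alpha$ is K\"ahler on $M_i'$. The segment from $\alpha_i$ to $\ell+t_*\beta_i$ stays close to $\ell+t_*\beta$, so it can only meet walls coming from $\Sigma'$. The signs agree at its two ends, so it meets none. By (P1), $M_i'=M_i$.

If $b_2=4$, then $\mathcal D_\ell$ is a single line. By (P1) and (P3) its very general point carries a Lagrangian fibration. The degenerate twistor deformation of this fibration is a family of K\"ahler manifolds realizing all periods in $\mathcal D_\ell$. Here $H^{1,1}$ has dimension $2$, so $\beta_i$ is determined by $p_i$. By openness of the K\"ahler condition, $\ell+t\beta_i$ is K\"ahler on the member with period $p_i$ for all $t\leq t_*$, with $t_*>0$ independent of large $i$. We conclude by (P1). Finally, $\Lambda$ has no isotropic vector if $b_2=3$.
\end{proof}

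\begin{lemma}\label{welldef}
Every $p\in\mathcal D_\ell$ is the period of a Lagrangian fibration in $\mathfrak M$ with class $\ell$. The isometry class $N_P$ of its completed base depends only on the plane $P$ determined by $p$.
\end{lemma}

\begin{proof}
For existence, apply Lemma \ref{compact} to very general periods $p_i\to p$.

Theorem \ref{family} and a diagonal argument show that, in any family as in section \ref{sectgh}, the completed base depends continuously on $s$ in the Gromov-Hausdorff topology. Now take two fibrations with period $p$. By (P1), their deformations over a very general nearby period in $\mathcal D_\ell$ coincide. By continuity their completed bases are isometric. So the isometry class is a function of $p$. It is constant along each line $\{\sigma+c\ell\}$, by the degenerate twistor deformation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cusp}]
Put $t_i=t(g_i)$, and let $W_i$ be the $3$-plane of $g_i$. With our scaling, $2\ell_{W_i}$ is the K\"ahler class of $g_i$ for a complex structure whose period lies in $\mathcal D_\ell$ and spans $W_i\cap\ell^\perp$. We can write $2\ell_{W_i}=\ell+t_i\beta_i$ with $q(\beta_i)=0$ and $q(\beta_i,\ell)=1$. The plane $W_i\cap\ell^\perp$ is the unique lift of $P(g_i)$ orthogonal to $\beta_i$.

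Consider the Eichler transvections
$$x\mapsto x+q(x,\ell)u-q(x,u)\ell-\tfrac12q(u)q(x,\ell)\ell,\qquad u\in\ell^\perp/\R\ell.$$
They fix $\ell$, act trivially on $\ell^\perp/\R\ell$, and act simply transitively on the set $\{\beta:q(\beta)=0,\ q(\beta,\ell)=1\}$. By (P1), a lattice of them consists of monodromy operators. After changing the markings, which affects neither $t_i$ nor $P(g_i)$, we may therefore assume that the $\beta_i$ are bounded.

Every subsequence then has a further subsequence along which the $\beta_i$ and the periods converge. By Lemma \ref{compact} we may take it to be a collapsing sequence. Its limit is $N_P$, by Theorem \ref{family} and Lemma \ref{welldef}.
\end{proof}

\section{Applications to maximal degenerations}\label{sectsyz}

In this section we prove Theorem \ref{main}. We write $\ve=1/|\log|\zeta||$.

\subsection{The metric limit}\label{sectlimit}
Let $\lambda=c_1(L)$ and $z=\log\zeta/2\pi\sqrt{-1}$, with $0\leq\re z<1$. By the standard description of maximal degenerations \cite{Sc}, \cite[Section 5]{EM},
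$$\mathcal N(x)=q(x,\ell)v-q(x,v)\ell,$$
where $\ell\in\lambda^\perp$ is primitive and isotropic, $v\perp\ell,\lambda$, and $q(v)>0$. Moreover, by the nilpotent orbit theorem the period of $X_\zeta$ is
$$\Omega=e^{z\mathcal N}a(\zeta)=a+z\big(v-q(a,v)\ell\big)-\tfrac12z^2q(v)\ell,$$
where $a$ is holomorphic at $\zeta=0$ and $q(a,\ell)=1$.

The $3$-plane $W$ of $g_\zeta$ has the orthogonal basis $\lambda,\re\Omega,\im\Omega$. We have $q(\re\Omega,\ell)=1$ and $q(\im\Omega,\ell)=0$, and $\im\Omega=(\im z)v+O(1)$ modulo $\ell$. Since $q(\re\Omega)=q(\im\Omega)$, it follows that
$$t(g_\zeta)=\frac2{q(\re\Omega)}=(1+o(1))\frac{8\pi^2\ve^2}{q(v)},\qquad P(g_\zeta)\to P={\rm span}(\lambda,v).$$
The scaling in Theorem \ref{cusp} multiplies $g_\zeta$ by $\sqrt{2t(g_\zeta)/q(\lambda)}$, which is asymptotic to a constant times $\ve$. Hence $(X_\zeta,\ve g_\zeta)$ converges to a fixed multiple of $N_P$. Together with section \ref{base} and Theorem \ref{measure}, this proves (a), and shows that the limit is homeomorphic to $\CP^n$.

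By the proof of Theorem \ref{cusp}, every sequence $\zeta_i\to0$ has a subsequence along which the rescaled $X_{\zeta_i}$ are hyperk\"ahler rotations of a collapsing sequence $(M_i,g_i)$. The maps $f_i$ are special Lagrangian fibrations of $X_{\zeta_i}$. By Proposition \ref{est}(ii), over each compact subset of $N_0$ the metric $g_i$ differs from a semi-flat hyperk\"ahler metric by $O(e^{-c/\sqrt{t_i}})=O(|\zeta_i|^{c'})$ in every $C^k$ norm. This is (b).

\subsection{The essential skeleton}
It remains to prove the following.

\begin{theorem}\label{skeleton}
There is a homeomorphism $Y:N_P\to\Sk(X)$. Both $Y$ and $Y^{-1}$ are H\"older continuous.
\end{theorem}

Since the family has a semistable model, further base change does not alter $\Sk(X)$. By base change and toroidal subdivision, and after replacing $L$ by a power, we obtain a projective semistable model $\mathcal X$ with two properties: $L$ extends to a relatively ample bundle, and all intersections of components $E_j$, $j\in\mathcal J$, of the central fiber are connected. The dual complex is then a subcomplex of the standard simplex in $\R^{\mathcal J}$, and $\Sk(X)$ is a subcomplex of it. Fix a K\"ahler form $\omega_{\mathcal X}\in c_1(L)$ near the central fiber, and sections $s_j$ defining $E_j$, with smooth Hermitian norms. Put
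$${\rm Log}=(-\ve\log|s_j|)_{j\in\mathcal J}:X_\zeta\to\R^{\mathcal J}.$$
These maps are uniformly bounded. We need three facts.
\begin{itemize}
\item[(S1)] The Ricci-flat form satisfies $\ve\omega_\zeta=\ve\omega_{\mathcal X}+\ddbar\psi$ with $|\psi|\leq C$ \cite[Theorem 1.4]{Li2}.
\item[(S2)] The images under ${\rm Log}$ of the normalized volume measures converge to a measure $\mu_{\Sk}$ on $\Sk(X)$, which is a positive multiple of Lebesgue measure on each maximal face and does not charge the other faces \cite{BJ}.
\item[(S3)] $\Sk(X)$ is a normal pseudomanifold of dimension $2n$. That is, all maximal faces have dimension $2n$, each $(2n-1)$-face lies in at most two of them, and the maximal faces containing a given point are connected through $(2n-1)$-faces containing that point.
\end{itemize}
For (S3), recall that $\Sk(X)$ is piecewise linearly homeomorphic to the dual complex of a minimal dlt model, and is a pseudomanifold \cite{NX}. Its links are dual complexes of log Calabi-Yau pairs, so those of positive dimension are connected \cite{KX}. This implies normality.

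\begin{proof}[Proof of Theorem \ref{skeleton}]
Choose $\zeta_i\to0$ giving a collapsing sequence $(M_i,g_i,f_i)$, and identify $N_P$ with $(N,d)$. We pass to subsequences freely.

\medskip
\noindent{\bf Step 1.} {\em There is a H\"older map $Y:N\to\Sk(X)$ with ${\rm Log}-Y\circ f_i\to0$ in $L^2(\mu_i)$.}

That potentials become convex in such limits is a theme of Li's work; see \cite{Li2,Li3}. Let $I$ be the complex structure of $X_{\zeta_i}$, and let $(I,J,K)$ be the hyperk\"ahler triple of $g_i$, with $f_i$ holomorphic for $J$. Choose the phase so that $\sqrt{t_i}\sigma_{s_i}=\omega_K+\sqrt{-1}\omega_I$. We may assume that $\sigma_{s_i}$ converges, and we give $N_0$ the affine structure of the limiting phase.

Fix a small $\delta>0$, and let $u$ be either $-\psi$ or $-\psi+\delta\,{\rm Log}_j$. By (S1), $u$ is uniformly bounded, and $\ve\omega_\zeta+\ddbar u\geq0$. Thus
\begin{equation}\label{psh}
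C\omega_I+\ddbar u\geq0\qquad\text{with respect to }I.
\end{equation}
Taking the trace and integrating by parts gives $\int|\nabla u|^2d\mu_i\leq C$. By Proposition \ref{est}(ii), the fiberwise averages of $u$ are bounded in $W^{1,2}_{\rm loc}(N_0)$, and they differ from $u$ by $o(1)$ in $L^2_{\rm loc}$. So $u-U\circ f_i\to0$ in $L^2(\mu_i)$ for a bounded function $U$ on $N_0$.

Let $I'$ be the complex structure determined by $\omega_I$ and the semi-flat metric. It is $T$-invariant and exponentially close to $I$. If $\xi$ is a constant combination of the $\xi_a$, then $w=I'\xi$ is horizontal and commutes with $\xi$. By the quaternion relations, $dy_a(w)$ is a constant multiple of the constant $\omega_V(\xi_a,\xi)$. So $w$ lifts a constant vector field of the affine chart, and every constant field arises in this way. With respect to $I'$,
$$\ddbar u(w,I'w)=\tfrac12(w^2u+\xi^2u).$$
Normalize $w$ to have length of order $1$, and test \eqref{psh} on $(w,Iw)$ against a nonnegative function pulled back from the base. The term $\xi^2u$ integrates to zero. Replacing $I$ by $I'$ causes an error $o(1)$, after integrating by parts twice. In the limit, the affine Hessian of $U$ is at least $-Cg_N$ in the sense of distributions.

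By Proposition \ref{holder}, $U$ is H\"older on $N$. Taking differences of these functions and dividing by $\delta$ gives a H\"older map $Y:N\to\R^{\mathcal J}$ with the stated convergence. By (S2), $Y_*\nu=\mu_{\Sk}$. Comparing supports gives $Y(N)=\Sk(X)$.

\medskip
\noindent{\bf Step 2.} {\em Let $\tau$ be a closed maximal face, and let $N_\tau$ be the closure of the preimage of its interior. Then}
\begin{equation}\label{morrey}
d(b,b')\leq C|Y(b)-Y(b')|^{1/2}\qquad\text{for }b,b'\in N_\tau.
\end{equation}

We bound the metric in logarithmic coordinates by intersection numbers, as is done in \cite{LT,OAI1}, and then use a Morrey-type estimate in the spirit of \cite{Li1}. The face $\tau$ corresponds to a point where components $E_0,\dots,E_{2n}$ meet. Choose local equations $z_1,\dots,z_{2n}$ of $E_1,\dots,E_{2n}$ which are ratios of sections of a power of $L$, and put $z_0=\zeta/(z_1\cdots z_{2n})$. For a small fixed $r$, the chart $\Omega_\tau=X_\zeta\cap\{|z_j|\leq r\}$ is the product of $\tau$ with a torus. Its coordinates are the arguments $\theta$ of the $z_j$ and
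$$x_j=\frac{\log(r/|z_j|)}{\log(r^{2n+1}/|\zeta|)}={\rm Log}_j+O(\ve).$$
In this chart $\mu_i\leq C\,dx\,d\theta$; see \cite[Section 3.1]{Li2}.

Fix $a\neq a'$, and fix the values of $z_j$ for $j\neq a,a'$. This defines an annulus in $\Omega_\tau$, lying over a segment parallel to an edge of $\tau$. It is contained in a one-dimensional component of an intersection of $2n-1$ divisors of bounded degree. By B\'ezout's theorem its $\omega_\zeta$-area is bounded, so its $g_i$-area is $O(\ve)$. If $\rho$ is $1$-Lipschitz for $g_i$, conformal invariance of the Dirichlet integral gives
$$\iint\big(|\partial_{x_a}\rho|^2+\ve^{-2}|\partial_{\theta_a}\rho|^2\big)dx_a\,d\theta_a\leq C$$
on this annulus.

Let $\bar\rho(x)$ be the average of $\rho$ over the torus. It has bounded energy on every segment parallel to an edge. Any two points $x,x'\in\tau$ are joined by at most $2n$ such segments, of total length $O(|x-x'|)$. Hence $\bar\rho$ has bounded $C^{1/2}$ seminorm on $\tau$. Also $\int_{\Omega_\tau}|\rho-\bar\rho|^2d\mu_i\leq C\ve^2$, by the Poincar\'e inequality on the torus.

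Apply this to the distance from a point of $f_i^{-1}(b)$. The averages converge along a subsequence to a function $R$ on $\tau$ with $C^{1/2}$ seminorm at most $C$. By Theorem \ref{family} and Step 1, $d(b,f_i(\cdot))-R\circ Y\circ f_i\to0$ in measure on $\Omega_\tau$. Points whose image under ${\rm Log}$ is close to a given compact subset of the interior of $\tau$ lie in $\Omega_\tau$. Therefore $d(b,\cdot)=R\circ Y$ almost everywhere over the interior of $\tau$, and by continuity on all of $N_\tau$. Evaluating at $b$ and $b'$ gives \eqref{morrey}.

\medskip
\noindent{\bf Step 3.} {\em $Y$ is injective.}

By Step 2, $Y:N_\tau\to\tau$ is a homeomorphism. Let $Z_\tau$ be its inverse. The closed sets $N_\tau$ cover $N$, because their union has full measure.

Let $x$ be an interior point of a $(2n-1)$-face shared by $\tau$ and $\tau'$, and suppose that $Z_\tau(x)\neq Z_{\tau'}(x)$. By (S3), $Z_\tau(x)$ then belongs to none of the other sets $N_{\tau''}$. So it has a neighborhood in the manifold $N$ which is contained in $N_\tau$. The map $Y$ sends this neighborhood injectively into the simplex $\tau$, and its image contains the boundary point $x$. This contradicts invariance of domain.

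Thus $Z_\tau=Z_{\tau'}$ on the common face, including its boundary by continuity. By the normality in (S3), all the maps $Z_\tau$ agree wherever two of them are defined. They glue to an inverse of $Y$, which is H\"older by \eqref{morrey}.
\end{proof}

This proves part (c), and with it Theorem \ref{main}.

\begin{thebibliography}{OAI2}
\bibitem[AV]{AV} E. Amerik, M. Verbitsky, {\em Rational curves and MBM classes on hyperk\"ahler manifolds: a survey}, arXiv:2011.08727.
\bibitem[BL]{BL} H. Blum, Y. Liu, {\em Valuative independence for Calabi-Yau varieties}, arXiv:2604.27890.
\bibitem[BJ]{BJ} S. Boucksom, M. Jonsson, {\em Tropical and non-Archimedean limits of degenerating families of volume forms}, J. \'Ec. polytech. Math. 4 (2017).
\bibitem[BM]{BM} M. Brown, E. Mazzon, {\em The essential skeleton of a product of degenerations}, arXiv:1712.07235.
\bibitem[CC0]{CC0} J. Cheeger, T. Colding, {\em Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).
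\bibitem[CC]{CC} J. Cheeger, T. Colding, {\em On the structure of spaces with Ricci curvature bounded below II, III}, J. Differential Geom. 54 (2000).
\bibitem[EM]{EM} P. Engel, M. Mauri, {\em Hyperk\"ahler SYZ conjecture}, arXiv:2610.12277.
\bibitem[Fr]{Fr} D. Freed, {\em Special K\"ahler manifolds}, Comm. Math. Phys. 203 (1999).
\bibitem[GTZ]{GTZ} M. Gross, V. Tosatti, Y. Zhang, {\em Collapsing of abelian fibered Calabi-Yau manifolds}, Duke Math. J. 162 (2013).
\bibitem[GTZ2]{GTZ2} M. Gross, V. Tosatti, Y. Zhang, {\em Gromov-Hausdorff collapsing of Calabi-Yau manifolds}, Comm. Anal. Geom. 24 (2016).
\bibitem[GW]{GW} M. Gross, P.M.H. Wilson, {\em Large complex structure limits of $K3$ surfaces}, J. Differential Geom. 55 (2000).
\bibitem[Hw]{Hw} J.-M. Hwang, {\em Base manifolds for fibrations of projective irreducible symplectic manifolds}, Invent. Math. 174 (2008).
\bibitem[Ki]{Kim} Y.-J. Kim, {\em Note on OpenAI's proof of the base of Lagrangian fibrations}, arXiv:2611.29056.
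\bibitem[KLSV]{KLSV} J. Koll\'ar, R. Laza, G. Sacc\`a, C. Voisin, {\em Remarks on degenerations of hyper-K\"ahler manifolds}, Ann. Inst. Fourier 68 (2018).
\bibitem[KX]{KX} J. Koll\'ar, C. Xu, {\em The dual complex of Calabi-Yau pairs}, Invent. Math. 205 (2016).
\bibitem[KS]{KS} M. Kontsevich, Y. Soibelman, {\em Homological mirror symmetry and torus fibrations}, in Symplectic geometry and mirror symmetry, World Scientific, 2001.
\bibitem[KS2]{KS2} M. Kontsevich, Y. Soibelman, {\em Affine structures and non-Archimedean analytic spaces}, Progr. Math. 244 (2006).
\bibitem[LY]{LY} P. Li, S.-T. Yau, {\em On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).
\bibitem[Li1]{Li1} Y. Li, {\em On collapsing Calabi-Yau fibrations}, J. Differential Geom. 117 (2021).
\bibitem[Li2]{Li2} Y. Li, {\em Uniform Skoda integrability and Calabi-Yau degeneration}, arXiv:2006.16961.
\bibitem[Li3]{Li3} Y. Li, {\em Valuative independence and metric SYZ conjecture}, arXiv:2605.00516.
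\bibitem[LT]{LT} Y. Li, V. Tosatti, {\em Diameter bounds for degenerating Calabi-Yau metrics}, J. Differential Geom. 127 (2024).
\bibitem[Ma]{Ma} D. Matsushita, {\em On deformations of Lagrangian fibrations}, Progr. Math. 315 (2016).
\bibitem[NX]{NX} J. Nicaise, C. Xu, {\em The essential skeleton of a degeneration of algebraic varieties}, Amer. J. Math. 138 (2016).
\bibitem[OO]{OO} Y. Odaka, Y. Oshima, {\em Collapsing $K3$ surfaces, tropical geometry and moduli compactifications of Satake, Morgan-Shalen type}, MSJ Memoirs 40 (2021).
\bibitem[OAI1]{OAI1} OpenAI, {\em The strong hyperk\"ahler SYZ conjecture}, preprint (2026), github.com/openai/math.
\bibitem[OAI2]{OAI2} OpenAI, {\em Projective-space bases of Lagrangian fibrations}, preprint (2026), github.com/openai/math.
\bibitem[OT]{OT} Z. Ouyang, G. Tian, {\em Compactification of metric moduli space of $K3$ surfaces}, arXiv:2512.13315.
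\bibitem[Sc]{Sc} W. Schmid, {\em Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).
\bibitem[SV]{SV} A. Soldatenkov, M. Verbitsky, {\em The abundance and SYZ conjectures in families of hyperk\"ahler manifolds}, \'Epijournal G\'eom. Alg\'ebrique 9 (2025).
\bibitem[SV2]{SV2} A. Soldatenkov, M. Verbitsky, {\em Hermitian-symplectic and K\"ahler structures on degenerate twistor deformations}, preprint (2024).
\bibitem[STZ]{STZ} J. Song, G. Tian, Z. Zhang, {\em Collapsing behavior of Ricci-flat K\"ahler metrics and long time solutions of the K\"ahler-Ricci flow}, preprint (2019).
\bibitem[Sz]{Sz} G. Sz\'ekelyhidi, {\em Gromov-Hausdorff limits of collapsing Calabi-Yau fibrations}, arXiv:2505.14939.
\bibitem[To0]{To0} V. Tosatti, {\em Limits of Calabi-Yau metrics when the K\"ahler class degenerates}, J. Eur. Math. Soc. 11 (2009).
\bibitem[To1]{To1} V. Tosatti, {\em Adiabatic limits of Ricci-flat K\"ahler metrics}, J. Differential Geom. 84 (2010).
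\bibitem[TZ]{TZ} V. Tosatti, Y. Zhang, {\em Collapsing hyperk\"ahler manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem[Ve1]{Ve1} M. Verbitsky, {\em Mapping class group and a global Torelli theorem for hyperk\"ahler manifolds}, Duke Math. J. 162 (2013); errata, 169 (2020).
\bibitem[Ve2]{Ve2} M. Verbitsky, {\em Degenerate twistor spaces for hyperk\"ahler manifolds}, J. Geom. Phys. 91 (2015).
\bibitem[Vo]{Vo} C. Voisin, {\em Sur la stabilit\'e des sous-vari\'et\'es lagrangiennes des vari\'et\'es symplectiques holomorphes}, in Complex projective geometry, Cambridge Univ. Press, 1992.
\end{thebibliography}

\end{document}
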